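\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kp}{\mathbb{K}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Mv}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\MAX}{\operatorname{MAX}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}

\begin{document}
\title[Uncomplemented ideals of separable $C^*$-algebras]{Uncomplemented ideals of separable $C^*$-algebras}
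\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a separable $C^*$-algebra in which the ideal of compact operators is not complemented as a Banach space. This answers the bounded linear lifting problem for $C^*$-algebras in the negative. We then show that a separable $C^*$-algebra is complemented in every separable $C^*$-algebra containing it as an ideal if and only if its corona algebra is subhomogeneous. The main tool is an estimate in the projective tensor norm for pairs of unitary representations of $\SL_3(\F_2[t])$. The same estimate shows that the reduced $C^*$-algebra of this group fails Grothendieck's approximation property. A higher rank version gives noncommutative $L^p$-spaces without the approximation property for all $p\ne2$.
\end{abstract}

\section{Introduction.}\label{section: intro}
Much of the algebraic structure of an operator algebra can be read off from its norms. The operator algebra products on an operator space correspond to its contractive quasi-multipliers (\cite{KP}). The ideals of a $C^*$-algebra are its $M$-ideals (\cite{HWW}), and matrix norms detect the one-sided ideals as well (\cite{BEZ}). M.~Kaneda's paper \cite{Ka}, which is our starting point, brings extreme points into this picture, and uses one to split a ternary ring of operators with a predual into a direct sum of ideals. Splitting is to be expected when there is a predual, since a weak$^*$-closed ideal of a von Neumann algebra is a direct summand. Without a predual, one has to ask whether an ideal splits off even as a Banach space. The example $c_0\subset\ell^\infty$ shows that separability is needed, and one arrives at a question which is much older than \cite{Ka}:
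\begin{quote}
Is every closed two-sided ideal $J$ of a separable $C^*$-algebra $A$ complemented? Equivalently, does $A\to A/J$ have a bounded linear lifting?
\end{quote}

The question goes back to the lifting theorems of the 1970s. T.~Ando (\cite{An}) and M.-D.~Choi and E.~G.~Effros (\cite{CE2}) showed that the answer is yes if $A/J$ has the bounded approximation property. If $A/J$ is nuclear, there is even a completely positive lifting (\cite{CE1}, see also \cite{Ar}). Completely positive liftings do not exist in general, by examples of J.~Anderson (\cite{And}) and S.~Wassermann (\cite{W}), and neither do completely bounded ones (see \cite{OR}). These obstructions are visible only in the matrix norms. W.~B.~Johnson and T.~Oikhberg (\cite{JO}) found uncomplemented $M$-ideals in separable Banach spaces which are not $C^*$-algebras. To our knowledge the question for $C^*$-algebras has remained open, even when $J$ is the algebra of compact operators; see \cite{JO}, \cite{OR}, and \cite{Oz} for discussions. We show that the answer is no, and we determine exactly the ideals $J$ for which it is always yes.

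In Section~\ref{section: pre} we fix notation and attach a seminorm on the group algebra of $\SL_{3n}(\F_2[t])$ to each pair of unitary representations.

Section~\ref{section: heis} contains the new estimate. Its source is an elementary fact. If $x$ and $y$ are anticommuting symmetries, then $(x+y)/\sqrt2$ is unitary, whereas if they commute, then $(x+y)/2$ is a partial isometry. So a linear map which turns one relation into the other has norm at least $\sqrt2$. Using many pairs at once we gain an exponential factor, with no appeal to matrix norms.

In Section~\ref{section: cauchy} we iterate this estimate and obtain a sequence of probability measures which is Cauchy for all of our seminorms, uniformly. This strategy comes from V.~Lafforgue's strong property~(T) (\cite{La}) and its use by Lafforgue and M.~de~la~Salle (\cite{LS}). The products of averages over root subgroups, and the way of changing one factor at a time, are taken from I.~Oppenheim (\cite{Op}) and T.~de~Laat and de~la~Salle (\cite{dLS2}).

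In Section~\ref{section: ideals} we construct a separable $C^*$-algebra in which the compact operators are not complemented (Theorem~\ref{th: main}). It is generated by the compact operators and a direct sum of finite-dimensional representations of a Kazhdan group, as in \cite{W}. We deduce that a separable $C^*$-algebra $J$ is complemented in all of its separable extensions if and only if $M(J)/J$ is subhomogeneous (Theorem~\ref{th: corona}).

Section~\ref{section: AP} concerns the approximation property. A.~Szankowski proved that $\B(\ell^2)$ fails it (\cite{Sz1}), and that the Schatten class $S_p$ fails the uniform approximation property for $p>80$ (\cite{Sz2}, see also \cite{PX}). For group algebras of higher rank lattices, the failure of the operator space versions is known from \cite{LS} and \cite{dLS1}. We show that $C^*_r(\SL_3(\F_2[t]))$ fails the Banach space approximation property itself (Theorem~\ref{th: AP}), and that $S_p$ fails the uniform approximation property for every $p\ne2$ in $(1,\infty)$ (Corollary~\ref{cor: UAP}).

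\section{Preliminaries.}\label{section: pre}
Ideals are closed and two-sided. A {\bf lifting} of a quotient map $q:A\to A/J$ is a linear map $\sigma$ with $q\sigma=\operatorname{id}$. A bounded lifting exists if and only if $J$ is complemented in $A$. We write $M(J)$ for the multiplier algebra of $J$, $\Kp(\Hi)$ for the compact operators on $\Hi$, and $\pt$ for the \emph{Banach space} projective tensor product.

\begin{lemma}\label{lm: CE}{\em (Choi-Effros \cite{CE1})} Every completely positive contraction from a separable nuclear $C^*$-algebra into a quotient $A/J$ lifts to a completely positive contraction into $A$.
\end{lemma}

\begin{lemma}\label{lm: groth}{\em (Grothendieck; \cite{LT}~Theorem~1.e.4)} Let $E$ be a Banach space. Suppose that $\xi=\sum_kx_k\otimes\rho_k\in E\pt E^*$ satisfies $\sum_k\rho_k(x_k)\ne0$, and that $\sum_k\rho(x_k)\rho_k(x)=0$ for all $\rho\in E^*$ and $x\in E$. Then $E$ fails the approximation property.
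\end{lemma}

A $C^*$-algebra is {\bf subhomogeneous} if the dimensions of its irreducible representations are bounded. By the Amitsur-Levitzki theorem, they are bounded by $d$ if and only if the algebra satisfies the standard polynomial identity of degree $2d$. Subhomogeneous $C^*$-algebras are nuclear.

Next we describe the groups. Let $R:=\F_2[t]$ and $V_a:=\{f\in R\;;\;\deg f<a\}$, where $\deg0=-\infty$. For $n\ge1$ put
$$\Gamma_n:=\SL_{3n}(R).$$
Divide the indices $1,\dots,3n$ into three consecutive blocks $I_1,I_2,I_3$ of size $n$, and denote the matrix units by $e_{rs}$. For distinct $i,j\in\{1,2,3\}$, let $E_{ij}(a)$ be the group of all matrices $1+x$, where $x$ is supported on $I_i\times I_j$ and has entries in $V_a$. It is a finite abelian group of exponent two. If $i,j,k$ are distinct, then $E_{ik}(c)$ commutes with $E_{ij}(a)$ and with $E_{jk}(b)$, and
\begin{equation}\label{eq: comm}
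(1+x)(1+y)=(1+y)(1+x)(1+xy)
\end{equation}
for $1+x\in E_{ij}(a)$ and $1+y\in E_{jk}(b)$.

We regard finitely supported measures as elements of $\C[\Gamma_n]$. The uniform probability measure on a finite subgroup $H$ is denoted by $[H]$, and we abbreviate $[ij]_a:=[E_{ij}(a)]$. If $c\ge a+b$, then $E_{ij}(a)E_{ik}(c)E_{jk}(b)$ is a group by Equation~(\ref{eq: comm}), and its uniform measure is
\begin{equation}\label{eq: swap}
[ij]_a\,[ik]_c\,[jk]_b=[jk]_b\,[ik]_c\,[ij]_a.
\end{equation}

Fix $2<p\le\infty$, and let $p'$ be the conjugate exponent. The reader interested only in liftings may take $p=\infty$ and $n=1$ throughout.

\begin{definition}\label{def: pair}A {\bf pair} $(u,\pi)$ consists of a homomorphism $u$ from $\Gamma_n$ into the unitary group of a unital $C^*$-algebra $\A$, and a homomorphism $\pi$ from $\Gamma_n$ into the unitary group of a von Neumann algebra $\Mv$ with a faithful normal tracial state $\tau$. If $p=\infty$, we put $L^p(\A):=\A$. If $p<\infty$, we require that $\A$ also be a von Neumann algebra with a faithful normal tracial state. For $\nu\in\C[\Gamma_n]$ we define
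$$T(\nu):=\sum_g\nu(g)\,u(g)\otimes\pi(g)^*\in L^p(\A)\pt L^{p'}(\Mv),\qquad N(\nu):=\|T(\nu)\|.$$
\end{definition}

For $g,h\in\Gamma_n$, the map
$$S_{g,h}(a\otimes b):=u(g)\,a\,u(h)\otimes\pi(h)^*\,b\,\pi(g)^*$$
is an isometry of $L^p(\A)\pt L^{p'}(\Mv)$, and $S_{g,h}T(\nu)=T(g\nu h)$. Hence
\begin{equation}\label{eq: ideal}
N(\alpha\nu\beta)\le N(\nu)\quad\text{for all probability measures }\alpha,\beta\in\C[\Gamma_n].
\end{equation}
Finally, we put
$$\kappa:=\frac n3\left(\frac12-\frac1p\right)-\frac1p.$$
Then $\kappa>0$ if and only if $n>6/(p-2)$. In particular, $\kappa=n/6$ for $p=\infty$.

\section{An estimate for Heisenberg groups}\label{section: heis}
In this section a pair $(u,\pi)$ is fixed. Let $c\ge1$, let $D\subset\{0,\dots,c\}$ be a set of $w\ge1$ consecutive integers, and put
$$F:=\spn\{t^\alpha\;;\;\alpha\in D\},\qquad F':=\spn\{t^{c-\alpha}\;;\;\alpha\in D\}.$$
Note that $FF'\subset V_{c+w}$. We begin with some linear algebra.

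\begin{lemma}\label{lm: select}Let $\varphi:V_{c+w}\to\F_2$ be linear, and let $h:=\lceil w/3\rceil$. Then there exist $f_1,\dots,f_h\in F$ and $g_1,\dots,g_h\in F'$ such that
\begin{enumerate}
\item[(i)]$\deg(f_lg_l)=c$ for all $l$;
\item[(ii)]$\deg(f_{l'}g_l)<c$ whenever $l<l'$;
\item[(iii)]$\varphi(f_{l'}g_l)=0$ whenever $l\ne l'$.
\end{enumerate}
\end{lemma}
\begin{proof}We first arrange (i) and (iii), with the degrees of the $f_l$ distinct. Suppose that $l<h$ pairs have been chosen, so that $3l<w$. The $f\in F$ with $\varphi(fg_1)=\dots=\varphi(fg_l)=0$ form a subspace of dimension at least $w-l$. The number of degrees of nonzero polynomials in a subspace equals its dimension. So all but at most $l$ of the $\alpha\in D$ occur as the degree of such an $f$. Likewise, for all but at most $l$ of the $\alpha\in D$ there is a $g\in F'$ of degree $c-\alpha$ with $\varphi(f_1g)=\dots=\varphi(f_lg)=0$. Since $3l<w$, some $\alpha$ has both properties and differs from $\deg f_1,\dots,\deg f_l$. This gives the next pair.

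Now renumber the pairs so that $\deg f_1>\dots>\deg f_h$. For $l<l'$ we get $\deg(f_{l'}g_l)=\deg f_{l'}+c-\deg f_l<c$.
\end{proof}

Let $i,j,k$ be distinct, and fix $r\in I_i$ and $s\in I_k$. Consider the finite abelian groups
$$\X:=\Big\{1+\sum_{q\in I_j}f_qe_{rq}\;;\;f_q\in F\Big\},\qquad\Y:=\Big\{1+\sum_{q\in I_j}g_qe_{qs}\;;\;g_q\in F'\Big\}.$$
Write $z(f):=1+fe_{rs}$ for $f\in R$. For $x\in\X$ and $y\in\Y$ with coordinates $f_q$ and $g_q$, write $x\cdot y:=\sum_qf_qg_q$. The elements $z(f)$ commute with $\X$ and $\Y$, and
\begin{equation}\label{eq: heis}
xy=yx\,z(x\cdot y),\qquad yx=xy\,z(x\cdot y).
\end{equation}
Put $Z_0:=z(V_c)$, $Z_1:=z(V_{c+1})$, $Z_2:=z(V_{c+w})$, and
$$\zeta:=[Z_0]-[Z_1].$$

\begin{lemma}\label{lm: heis}Both $N([\X]\,\zeta\,[\Y])$ and $N([\Y]\,\zeta\,[\X])$ are at most $2^{-\kappa w}$.
\end{lemma}
\begin{proof}We use only the relations~(\ref{eq: heis}), which are symmetric in $\X$ and $\Y$ once $D$ is replaced by $c-D$. So it suffices to treat the first expression.

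$\underline{\text{Step 1: Central characters.}}$ All characters of $Z_2$ take values in $\{\pm1\}$. Let $\psi$ be the nontrivial character of $Z_1$ which is trivial on $Z_0$. Then $\zeta=|Z_1|^{-1}\sum_{z\in Z_1}\psi(z)z$. For a character $\chi$ of $Z_2$, define projections
$$P_\chi:=\frac1{|Z_1|}\sum_{z\in Z_1}\psi(z)\chi(z)u(z),\qquad Q_\chi:=\frac1{|Z_2|}\sum_{z\in Z_2}\chi(z)\pi(z).$$
They commute with $u(\X\cup\Y)$ and $\pi(\X\cup\Y)$, respectively. Since $\pi(z)^*=\sum_\chi\chi(z)Q_\chi$ for $z\in Z_2$, we have $T(\zeta)=\sum_\chi P_\chi\otimes Q_\chi$. Let $S$ be the average of the isometries $S_{x,y}$ over $x\in\X$ and $y\in\Y$. Then $S$ is a contraction, $SS_{x,y}=S$ for such $x$ and $y$, and
\begin{equation}\label{eq: blocks}
T([\X]\,\zeta\,[\Y])=\sum_\chi S(P_\chi\otimes Q_\chi).
\end{equation}

$\underline{\text{Step 2: Two families of elements.}}$ Fix $\chi$, and write $P:=P_\chi$ and $Q:=Q_\chi$. Define $\varphi$ by $\chi(z(f))=(-1)^{\varphi(f)}$. Apply Lemma~\ref{lm: select} in each of the $n$ coordinates $q\in I_j$, and list the resulting pairs one coordinate after another. Elements supported in different coordinates have $x\cdot y=0$. With $m:=n\lceil w/3\rceil$, we therefore obtain $x_1,\dots,x_m\in\X$ and $y_1,\dots,y_m\in\Y$ such that
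\begin{enumerate}
\item[(a)]$z(x_l\cdot y_l)\in Z_1\setminus Z_0$ for all $l$;
\item[(b)]$z(x_{l'}\cdot y_l)\in Z_0$ whenever $l<l'$;
\item[(c)]$\chi(z(x_{l'}\cdot y_l))=1$ whenever $l\ne l'$.
\end{enumerate}
Put $\epsilon_l:=\chi(z(x_l\cdot y_l))$. By (a), the two representations satisfy opposite relations:
\begin{equation}\label{eq: opposite}
\pi(x_ly_l)Q=\epsilon_l\,\pi(y_lx_l)Q,\qquad u(x_ly_l)P=-\epsilon_l\,u(y_lx_l)P.
\end{equation}
Let $\gamma_l:=1$ if $\epsilon_l=1$, and $\gamma_l:=\sqrt{-1}$ if $\epsilon_l=-1$. For $\omega\in\{\pm1\}^m$ put
$$d_\omega:=(x_1+\omega_1\gamma_1y_1)\cdots(x_m+\omega_m\gamma_my_m)\in\C[\Gamma_n],$$
$$a_\omega:=u(d_\omega)P,\qquad b_\omega:=\pi(d_\omega)Q.$$

The elements $x_l$ and $y_l$ are involutions, so
$$(x_l+\omega_l\gamma_ly_l)^*(x_l+\omega_l\gamma_ly_l)=2+\omega_l(\gamma_lx_ly_l+\overline{\gamma_l}\,y_lx_l).$$
By Equation~(\ref{eq: opposite}) and the choice of $\gamma_l$, we have $u(\gamma_lx_ly_l+\overline{\gamma_l}\,y_lx_l)P=0$. Hence each factor of $a_\omega$ is $\sqrt2$ times a unitary of $P\A P$, and
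\begin{equation}\label{eq: a}
\|a_\omega\|_p=2^{m/2}\|P\|_p.
\end{equation}

On the other hand, Equation~(\ref{eq: opposite}) shows that $v_l:=\gamma_l\pi(x_ly_l)Q$ is a self-adjoint unitary of $Q\Mv Q$, and
$$\pi(x_l+\omega_l\gamma_ly_l)Q=\pi(x_l)(Q+\omega_lv_l).$$
By (c), the elements $\pi(x_l)Q$ and $\pi(y_l)Q$ commute with $\pi(x_{l'})Q$ and $\pi(y_{l'})Q$ for $l\ne l'$. Therefore the $q_\omega:=\prod_l\frac12(Q+\omega_lv_l)$ are mutually orthogonal projections with sum $Q$, and $b_\omega=2^m\pi(x_1\cdots x_m)q_\omega$. By H\"older's inequality,
\begin{equation}\label{eq: b}
2^{-m}\sum_\omega\|b_\omega\|_{p'}=\sum_\omega\tau(q_\omega)^{1/p'}\le2^{m/p}\|Q\|_{p'}.
\end{equation}

$\underline{\text{Step 3: Averaging.}}$ For $\Lambda\subset\{1,\dots,m\}$, let $g_\Lambda$ be the ordered product whose $l$-th factor is $y_l$ if $l\in\Lambda$, and $x_l$ otherwise. Then $d_\omega=\sum_\Lambda\big(\prod_{l\in\Lambda}\omega_l\gamma_l\big)g_\Lambda$. By the orthogonality of the functions $\omega\mapsto\prod_{l\in\Lambda}\omega_l$,
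\begin{equation}\label{eq: expand}
2^{-m}\sum_\omega a_\omega\otimes b_\omega^*=\sum_\Lambda u(g_\Lambda)P\otimes Q\pi(g_\Lambda)^*.
\end{equation}
In $g_\Lambda$, move the factors from $\X$ to the left. An $x_{l'}$ only has to pass those $y_l$ with $l<l'$. So (b) gives $g_\Lambda=xyz$ with $x\in\X$, $y\in\Y$, and $z\in Z_0$. For $z\in Z_0$ we have $u(z)P=\chi(z)P$ and $\pi(z)Q=\chi(z)Q$, and these two signs cancel in the tensor product. Thus each of the $2^m$ terms on the right of Equation~(\ref{eq: expand}) has the form $S_{x,y}(P\otimes Q)$. Applying $S$ gives
$$2^m\,S(P\otimes Q)=S\Big(2^{-m}\sum_\omega a_\omega\otimes b_\omega^*\Big).$$
By (\ref{eq: a}) and (\ref{eq: b}), we conclude that
\begin{equation}\label{eq: oneblock}
\|S(P_\chi\otimes Q_\chi)\|\le2^{-m(1/2-1/p)}\|P_\chi\|_p\|Q_\chi\|_{p'}.
\end{equation}

$\underline{\text{Step 4: Summation.}}$ We have $\sum_\chi Q_\chi=1$. Since each character of $Z_1$ has $2^{w-1}$ extensions to $Z_2$, we also have $\sum_\chi P_\chi=2^{w-1}$. Hence
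$$\sum_\chi\|P_\chi\|_p\|Q_\chi\|_{p'}\le2^{(w-1)/p}.$$
This is H\"older's inequality if $p<\infty$, and it follows from $\|P_\chi\|\le1$ if $p=\infty$. As $m\ge nw/3$, the lemma follows from (\ref{eq: blocks}) and (\ref{eq: oneblock}).
\end{proof}

\begin{proposition}\label{pr: move}Let $i,j,k$ be distinct, let $a,b,c\ge L\ge2$, and suppose that $\max\{a,b\}\ge c$. Put $\Delta:=[ik]_c-[ik]_{c+1}$. Then both $N([ij]_a\,\Delta\,[jk]_b)$ and $N([jk]_b\,\Delta\,[ij]_a)$ are at most $n^22^{-\kappa(L-1)}$.
\end{proposition}
\begin{proof}Take $D:=\{1,\dots,L-1\}$ if $b\ge c$, and $D:=\{c-L+1,\dots,c-1\}$ otherwise. In either case $w=L-1$, $F\subset V_a$, and $F'\subset V_b$.

We pass from $E_{ik}(c)$ to $E_{ik}(c+1)$ by adjoining the $n^2$ elements $1+t^ce_{rs}$, for $r\in I_i$ and $s\in I_k$, one at a time. Suppose that one step leads from $H$ to $H'$, and let $\X$, $\Y$, and $\zeta$ correspond to that choice of $r$ and $s$. Then $[H]-[H']=[H]\zeta$. Since $\X\subset E_{ij}(a)$, $\Y\subset E_{jk}(b)$, and $H$ commutes with $\X$, we have
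$$[ij]_a\,([H]-[H'])\,[jk]_b=[ij]_a\,[H]\;\big([\X]\,\zeta\,[\Y]\big)\;[jk]_b.$$
By (\ref{eq: ideal}) and Lemma~\ref{lm: heis}, the seminorm of this element is at most $2^{-\kappa(L-1)}$. Adding the $n^2$ steps gives the first estimate. The second follows in the same way from the second estimate of Lemma~\ref{lm: heis}.
\end{proof}

\section{A Cauchy sequence of measures}\label{section: cauchy}
Consider the two families of probability measures
\begin{align*}
W(a_1,\dots,a_6)&:=[12]_{a_1}[13]_{a_2}[23]_{a_3}[21]_{a_4}[31]_{a_5}[32]_{a_6},\\
W'(a_1,\dots,a_6)&:=[23]_{a_1}[13]_{a_2}[12]_{a_3}[32]_{a_4}[31]_{a_5}[21]_{a_6}.
\end{align*}
In either product, any three consecutive factors are of type $[ij][ik][jk]$ or $[jk][ik][ij]$. So Proposition~\ref{pr: move} applies to each of the four inner factors. Moreover, Equation~(\ref{eq: swap}) shows that
\begin{equation}\label{eq: WW}
W(a_1,a_2,a_3,a_4,a_5,a_6)=W'(a_3,a_2,a_1,a_6,a_5,a_4)
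\end{equation}
whenever $a_2\ge a_1+a_3$ and $a_5\ge a_4+a_6$. This identity turns the two outer factors into inner ones.

\begin{definition}\label{def: mu}For $L\ge2$, let $\mu_L:=W(L,2L,L,L,2L,L)$.
\end{definition}
By Equation~(\ref{eq: swap}), we have $\mu_L=[U_L^+][U_L^-]$, where $U_L^+$ is the finite group $E_{12}(L)E_{13}(2L)E_{23}(L)$ and $U_L^-$ is its transpose.

\begin{theorem}\label{th: cauchy}Let $2<p\le\infty$ and $n>6/(p-2)$. There are numbers $\delta_L>0$, depending only on $L$, $n$, and $p$, such that $\delta_L\to0$ as $L\to\infty$, and
$$N(\mu_L-\mu_{2^jL})\le\delta_L$$
for every pair $(u,\pi)$, every $L\ge2$, and every $j\ge0$. In particular, $T(\mu_{2^j})$ converges in $L^p(\A)\pt L^{p'}(\Mv)$ as $j\to\infty$.
\end{theorem}
\begin{proof}We call the $a_i$ \emph{levels}. A \emph{move} changes one inner level of $W$ or $W'$ from $c$ to $c+1$ or back, provided that all levels are at least $L$ and one of the two neighboring levels is at least $c$. By Proposition~\ref{pr: move} and (\ref{eq: ideal}), a move changes the measure by at most $n^22^{-\kappa(L-1)}$ in the seminorm $N$. We pass from $\mu_L$ to $\mu_{2L}$ as follows:
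\begin{align*}
\mu_L&\;\longrightarrow\;W(L,2L,2L,2L,2L,L)&&\text{($2L$ moves)}\\
&\;\longrightarrow\;W(L,4L,4L,4L,4L,L)&&\text{($8L$ moves)}\\
&\;\longrightarrow\;W(L,4L,2L,2L,4L,L)&&\text{($4L$ moves)}\\
&\;\;=\;\;W'(2L,4L,L,L,4L,2L)&&\text{(Equation~(\ref{eq: WW}))}\\
&\;\longrightarrow\;W'(2L,4L,2L,2L,4L,2L)&&\text{($2L$ moves)}\\
&\;\;=\;\;\mu_{2L}&&\text{(Equation~(\ref{eq: WW})).}
\end{align*}
In the second line the four inner levels are raised in rotation, so the one being raised from $c$ has an inner neighbor of level at least $c$. In the other three lines with moves, only $a_3$ and $a_4$ change, and they never exceed their neighbors $a_2$ and $a_5$. Thus all the moves are allowed, and
$$N(\mu_L-\mu_{2L})\le16n^2L\,2^{-\kappa(L-1)}.$$
Since $\kappa>0$, we may take $\delta_L:=\sum_{j\ge0}16n^2\,2^jL\,2^{-\kappa(2^jL-1)}$.
\end{proof}

\section{Ideals without complements}\label{section: ideals}
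In this section $p=\infty$, $n=1$, and $\Gamma:=\Gamma_1=\SL_3(R)$.

We first construct some finite-dimensional representations. For $l\ge1$, let $G_l$ be the image of $\Gamma$ in $\SL_3(R/t^lR)$. For $l\ge2$, let $C_l$ be the kernel of $G_l\to G_{l-1}$. Its elements have the form $1+t^{l-1}a$ with $a\in\M_3(\F_2)$, and each $b\in\M_3(\F_2)$ defines a character of $C_l$ by
$$\chi_b(1+t^{l-1}a):=(-1)^{\tr(ab)}.$$
Fix a matrix $b$ whose characteristic polynomial is irreducible over $\F_2$. Let $\pi_l:\Gamma\to\M_{d_l}(\C)$ be the unitary representation obtained by inducing $\chi_b$ from $C_l$ to $G_l$. We equip $\M_{d_l}:=\M_{d_l}(\C)$ with its normalized trace $\tau_l$.

\begin{lemma}\label{lm: disjoint}If $l>k\ge2$, then $N(\mu_L)\le\delta_L$ for the pair $(\pi_l,\pi_k)$ and every $L\ge2$.
\end{lemma}
\begin{proof}Put $h_{ij}:=1+t^{l-1}e_{ij}\in\Gamma$, and consider the probability measure
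$$\theta:=\tfrac18(1+h_{12})(1+h_{13})(1+h_{23})\in\C[\Gamma].$$
The restriction of $\pi_l$ to the normal subgroup $C_l$ is a direct sum of characters $\chi_{b'}$ with $b'$ similar to $b$. Such a $b'$ has no eigenvalue in $\F_2$, so it is not upper triangular. Hence $b'_{ji}=1$ for some $i<j$, and $\chi_{b'}$ takes the value $-1$ on the image of $h_{ij}$. It follows that $\pi_l(\theta)=0$. On the other hand, $\pi_k(h_{ij})=1$, since $k<l$.

If $L'\ge l$, then $h_{ij}\in U_{L'}^+$ for $i<j$, so $\mu_{L'}=\theta\mu_{L'}$. Therefore
$$T(\mu_{L'})=\sum_g\mu_{L'}(g)\,\pi_l(\theta)\pi_l(g)\otimes\pi_k(g)^*=0.$$
Now apply Theorem~\ref{th: cauchy} with $L'=2^jL\ge l$.
\end{proof}

Let $\pi(g):=(\pi_l(g))_{l\ge2}\in\prod_l\M_{d_l}$, and let $u(g)$ be its image in $\prod_l\M_{d_l}/\bigoplus_l\M_{d_l}$. Let $B$ be the separable $C^*$-algebra generated by $u(\Gamma)$.

\begin{proposition}\label{pr: nolift}Let $L\ge2$. Suppose that $\Phi_k:B\to\M_{d_k}$ $(k\ge2)$ are linear maps such that $\|\Phi_k(u(g))-\pi_k(g)\|\to0$ for every $g\in\supp\mu_L$. Then $\liminf_k\|\Phi_k\|\ge1/\delta_L$.
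\end{proposition}
\begin{proof}Fix $k$. We claim that $N(\mu_L)\le\delta_L$ for the pair $(u,\pi_k)$. For $y\in\M_{d_k}$ and $L'\ge2$, put
$$\nu_{y,L'}:=\sum_g\mu_{L'}(g)\,\tau_k(y\pi_k(g)^*)\,g\in\C[\Gamma].$$
Lemma~\ref{lm: disjoint} gives $\|\pi_l(\nu_{y,L'})\|\le\delta_{L'}\|y\|$ for all $l>k$. Hence $\|u(\nu_{y,L'})\|\le\delta_{L'}\|y\|$, which tends to $0$ as $L'\to\infty$. The elements $u(\nu_{y,L'})$ are the slices of $T(\mu_{L'})\in B\pt L^1(\M_{d_k})$. Since $L^1(\M_{d_k})$ is finite-dimensional, it follows that $N(\mu_{L'})\to0$. By Theorem~\ref{th: cauchy}, $N(\mu_L)\le\delta_L+N(\mu_{2^jL})$ for all $j$, and the claim follows.

The bilinear form $(a,y)\mapsto\tau_k(\Phi_k(a)y)$ on $B\times L^1(\M_{d_k})$ has norm at most $\|\Phi_k\|$. Evaluating it on $T(\mu_L)$, we obtain
$$\Big|\sum_g\mu_L(g)\,\tau_k\big(\Phi_k(u(g))\pi_k(g)^*\big)\Big|\le\delta_L\|\Phi_k\|.$$
The left-hand side tends to $1$ as $k\to\infty$.
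\end{proof}

Represent $\prod_l\M_{d_l}$ by block diagonal operators on $\Hi:=\bigoplus_l\C^{d_l}$. The compact ones among them form $\bigoplus_l\M_{d_l}$, so $B$ is a $C^*$-subalgebra of the Calkin algebra $\B(\Hi)/\Kp(\Hi)$. We can now prove the main theorem.

\begin{theorem}\label{th: main}The ideal $\Kp(\Hi)$ is not complemented, as a Banach space, in the separable unital $C^*$-algebra $A:=C^*(\pi(\Gamma))+\Kp(\Hi)$.

More precisely, if $\Phi:B\to\B(\Hi)$ is a linear map such that $\Phi(u(g))-\pi(g)$ is compact for every $g$ in the finite set $\supp\mu_L$, then $\|\Phi\|\ge1/\delta_L$.
\end{theorem}
\begin{proof}Let $\Phi_k(a)$ be the compression of $\Phi(a)$ to $\C^{d_k}$. The diagonal blocks of a compact operator tend to $0$ in norm, so the second assertion follows from Proposition~\ref{pr: nolift}. A lifting of $A\to A/\Kp(\Hi)=B$ satisfies its hypothesis for every $L$. Since $\delta_L\to0$, no lifting is bounded.
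\end{proof}

The theorem has a consequence for operator spaces. An operator space $E$ has the {\bf $\lambda$-local lifting property} (\cite{Oz}) if, for every complete contraction from $E$ into a quotient of a $C^*$-algebra, the restriction to each finite-dimensional subspace has a lifting of completely bounded norm at most $\lambda$. The question whether every maximal operator space has this property is closely tied to the lifting problem (see \cite{Oz}).

\begin{corollary}\label{cor: max}The separable maximal operator space $\MAX(B)$ fails the $\lambda$-local lifting property for every $\lambda$.
\end{corollary}
\begin{proof}The inclusion of $B$ into the Calkin algebra is a complete contraction on $\MAX(B)$. Suppose that its restriction to $\spn\{u(g)\;;\;g\in\supp\mu_L\}$ has a lifting of completely bounded norm at most $\lambda$. Since $\B(\Hi)$ is an injective operator space, this lifting extends to a map $\Phi:\MAX(B)\to\B(\Hi)$ of norm at most $\lambda$. By Theorem~\ref{th: main}, $\lambda\ge1/\delta_L$, which is false for large $L$.
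\end{proof}

Next we characterize, in terms of multipliers, the ideals that are always complemented.

\begin{theorem}\label{th: corona}Let $J$ be a separable $C^*$-algebra. Then the following are equivalent:
\begin{enumerate}
\item[(i)]$J$ is complemented in every separable $C^*$-algebra which contains it as an ideal;
\item[(ii)]$M(J)/J$ is subhomogeneous;
\item[(iii)]for every separable $C^*$-algebra $A$ which contains $J$ as an ideal, $A\to A/J$ has a completely positive contractive lifting.
\end{enumerate}
\end{theorem}
\begin{proof}The implication (iii)$\Rightarrow$(i) is clear.

$\underline{\text{(ii)}\Rightarrow\text{(iii):}}$ Let $\beta:A/J\to M(J)/J$ be the Busby map, so that $A$ is the pullback $\{(x,a)\in M(J)\oplus A/J\;;\;x+J=\beta(a)\}$. The image of $\beta$ is separable and subhomogeneous, hence nuclear. By Lemma~\ref{lm: CE}, it has a completely positive contractive lifting $s$ into $M(J)$. Then $a\mapsto(s(\beta(a)),a)$ is the required lifting.

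$\underline{\text{(i)}\Rightarrow\text{(ii):}}$ Assume that $M(J)/J$ is not subhomogeneous. Let $h\in J$ be a strictly positive contraction. For $0\le\alpha<\beta\le1$, let $J(\alpha,\beta)$ be the hereditary $C^*$-subalgebra of $J$ generated by the elements $f(h)$ with $f\in C_0((\alpha,\beta))$.

We first show that no $J(0,\beta)$ is subhomogeneous. Choose $f\in C([0,1])$ with $f(0)=1$ and $f=0$ on $[\beta,1]$. Then $1-f(h)\in J$, so each $x\in M(J)$ agrees with $f(h)xf(h)$ modulo $J$. The latter element is the strict limit of the bounded sequence $h^{1/k}f(h)xf(h)h^{1/k}$, which lies in $J(0,\beta)$. Hence any standard identity satisfied by $J(0,\beta)$ would hold in $M(J)/J$, contrary to our assumption.

The algebra $J(0,\beta)$ is the closure of the increasing union of the $J(\alpha,\beta)$ as $\alpha\downarrow0$. So we can choose $1=\beta_2>\beta_3>\cdots>0$, with $\beta_{l+1}\le\beta_l/2$, such that $D_l:=J(\beta_{l+1},\beta_l)$ has an irreducible representation of dimension at least $d_l$. The $D_l$ are mutually orthogonal, and $\|xh\|,\|hx\|\le\beta_l\|x\|$ for $x\in D_l$.

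Since $D_l$ is hereditary, its irreducible representation is the restriction of an irreducible representation $\rho_l$ of $J$ to the essential subspace of $\rho_l(D_l)$. Extend $\rho_l$ to $M(J)$. Choose a $d_l$-dimensional subspace $E_l$ of that essential subspace, and let $\Psi_l:M(J)\to\B(E_l)=\M_{d_l}$ be the compression of $\rho_l$ to $E_l$. Then $\Psi_l(D_k)=\{0\}$ for $k\ne l$. Also $\|\Psi_l(xh)\|\le\beta_l\|x\|$ for $x\in J$. Since $Jh$ is dense in $J$, the contraction $\Psi:=(\Psi_l)_l$ maps $J$ into $\bigoplus_l\M_{d_l}$.

By Kadison's transitivity theorem, the $x\in D_l$ for which $E_l$ reduces $\rho_l(x)$ form a $C^*$-algebra which $\Psi_l$ maps homomorphically onto $\M_{d_l}$. By Lemma~\ref{lm: CE}, there is a contraction $\Theta_l:\M_{d_l}\to D_l$ with $\Psi_l\Theta_l=\operatorname{id}$. For $(x_l)\in\prod_l\M_{d_l}$, the series $\Theta((x_l)):=\sum_l\Theta_l(x_l)$ has bounded partial sums, and it converges strictly because $\sum_l\beta_l<\infty$. We have thus obtained linear contractions
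$$\prod_l\M_{d_l}\stackrel{\Theta}{\longrightarrow}M(J)\stackrel{\Psi}{\longrightarrow}\prod_l\M_{d_l}$$
with $\Psi\Theta=\operatorname{id}$, $\Theta\big(\bigoplus_l\M_{d_l}\big)\subset J$, and $\Psi(J)\subset\bigoplus_l\M_{d_l}$.

Let $A\subset M(J)$ be the separable $C^*$-algebra generated by $J$ and $\Theta(C^*(\pi(\Gamma)))$. Then $\Theta$ induces a contraction $\dot\Theta:B\to A/J$. Suppose that $\sigma:A/J\to A$ is a bounded lifting. For every $g\in\Gamma$ we have $\sigma\dot\Theta(u(g))-\Theta(\pi(g))\in J$. Hence the maps $\Phi_k:=\Psi_k\sigma\dot\Theta$ satisfy the hypothesis of Proposition~\ref{pr: nolift} for every $L$. This gives $\|\sigma\|\ge1/\delta_L$ for every $L$, which is absurd. So (i) fails.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The algebra $B$ is a quotient of the full group $C^*$-algebra of $\Gamma$, and hence of that of the free group on countably many generators. Both kernels are uncomplemented, since a bounded lifting to either algebra would give one to $C^*(\pi(\Gamma))$.
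\item A quotient map onto a separable Banach space which has a Lipschitz right inverse has a bounded linear one (\cite{GK}). So the quotient map in Theorem~\ref{th: main} has no Lipschitz right inverse.
\end{enumerate}
\end{remark}

\section{Approximation properties}\label{section: AP}
We now apply Theorem~\ref{th: cauchy} to pairs in which both representations have the regular character. The argument is the trace argument that goes back to P.~Enflo (\cite{En}). We denote the von Neumann algebra of a discrete group $G$ by $\operatorname{VN}(G)$.

\begin{theorem}\label{th: AP}
\begin{enumerate}
\item Let $\A$ be a unital $C^*$-algebra with a tracial state $\tau$, and let $u$ be a homomorphism from $\SL_3(\F_2[t])$ into its unitary group such that $\tau(u(g))=0$ for $g\ne1$. Then $\A$ fails the approximation property. In particular, so do the reduced and the full $C^*$-algebra of this group.
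\item Let $2<p\le\infty$ and $n>6/(p-2)$. Then both $L^p(\operatorname{VN}(\Gamma_n))$ and $L^{p'}(\operatorname{VN}(\Gamma_n))$ fail the approximation property.
\end{enumerate}
\end{theorem}
\begin{proof}In (1), take $p=\infty$ and $n=1$. Let $\Mv$ be the weak closure of $\A$ in the GNS representation of $\tau$, and let $\pi(g)$ be the image of $u(g)$. In (2), let $\A=\Mv=\operatorname{VN}(\Gamma_n)$, and let $u=\pi$ be the regular representation. In both cases put $E:=L^p(\A)$. The trace pairing defines a contraction $L^{p'}(\Mv)\to E^*$, and there is a natural contraction $E\to L^2(\Mv)$.

By Theorem~\ref{th: cauchy}, the limit $\xi:=\lim_jT(\mu_{2^j})$ exists in $E\pt L^{p'}(\Mv)$. Each $T(\mu_L)$ has trace $\sum_g\mu_L(g)\tau(\pi(g)\pi(g)^*)=1$, so $\xi$ has trace $1$. Let $\rho\in E^*$ and $x\in E$. The $\pi(g)$ are orthonormal in $L^2(\Mv)$, so the Cauchy-Schwarz and Bessel inequalities give
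$$\Big|\sum_g\mu_L(g)\,\rho(u(g))\,\tau(x\pi(g)^*)\Big|\le\|\rho\|\,\|\mu_L\|_{\ell^2}\,\|x\|_2\le\|\rho\|\,|U_L^+|^{-1/2}\,\|x\|_2.$$
The right-hand side tends to $0$ as $L\to\infty$. Hence $\xi$ annihilates every $\rho\otimes x$, and $E$ fails the approximation property by Lemma~\ref{lm: groth}.

In (2), the space $E$ is the dual of $L^{p'}(\Mv)$. So Lemma~\ref{lm: groth}, applied to $\xi$ with its factors interchanged, shows that $L^{p'}(\Mv)$ fails the approximation property as well.
\end{proof}

Linear groups are exact (\cite{GHW}), so $C^*_r(\SL_3(\F_2[t]))$ is an exact $C^*$-algebra without the approximation property. The space $L^p(\operatorname{VN}(\Gamma_n))$ is contractively complemented in $L^p(\operatorname{VN}(G))$ for $G:=\bigcup_n\Gamma_n$. Thus for this one group, $L^p(\operatorname{VN}(G))$ fails the approximation property for all $1\le p\le\infty$ other than $2$.

\begin{corollary}\label{cor: UAP}For $1<p<\infty$ and $p\ne2$, the Schatten class $S_p$ fails the uniform approximation property.
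\end{corollary}
\begin{proof}Choose $n$ such that $E_p:=L^p(\operatorname{VN}(\Gamma_n))$ fails the approximation property. Let $\lambda_l$ be the regular representation of the image of $\Gamma_n$ modulo $t^l$, acting on $\C^{k_l}$. For $1<q<\infty$, let $Y_q$ be the ultraproduct of the spaces $L^q(\M_{k_l})$ along a fixed free ultrafilter.

For $x\in\C[\Gamma_n]$, the norms $\|\lambda_l(x)\|$ are bounded, and each moment of $\lambda_l(x^*x)$ eventually equals the corresponding moment in $\operatorname{VN}(\Gamma_n)$. So $x\mapsto(\lambda_l(x))_l$ extends to isometries $j_q:E_q\to Y_q$, and $j_p$ and $j_{p'}$ preserve the trace pairing. Pairing with $j_{p'}(E_{p'})$ therefore gives a contraction $Y_p\to E_{p'}^*=E_p$ which is a left inverse of $j_p$. Thus $E_p$ is complemented in $Y_p$, which in turn is complemented in an ultrapower of $S_p$. That ultrapower fails the approximation property. But every ultrapower of a space with the uniform approximation property has the bounded approximation property (\cite{He}).
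\end{proof}

Our proof uses involutions and finite subgroups of unbounded order, so it does not apply as it stands to $\SL_3(\Z)$. We leave open whether the estimate of Section~\ref{section: heis} has a counterpart for that group. We also do not know whether the quotient in Theorem~\ref{th: main} can be chosen to be exact.

\section*{Appendix: A short proof of Szankowski's result}
The following theorem is due to Szankowski. We include it because it follows at once from the case $p=\infty$, $n=1$ of our estimate.

\medskip
\noindent\textbf{Theorem A.1.} (Szankowski \cite{Sz1}) {\em $\B(\ell^2)$ fails the approximation property.}

\begin{proof}Let $\pi_l$ be as in Section~\ref{section: ideals}. If $g\ne1$, then for large $l$ the image of $g$ in $G_l$ lies outside the normal subgroup $C_l$, and so $\tau_l(\pi_l(g))=0$. An ultralimit of the $\tau_l$ is therefore a tracial state on $\prod_l\M_{d_l}$ to which Theorem~\ref{th: AP}~(1) applies. The algebra $\prod_l\M_{d_l}$ is complemented in $\B(\Hi)$ by the block diagonal projection, and the approximation property passes to complemented subspaces.
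\end{proof}

\end{document}
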